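\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\bigo}{\mathcal{O}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}
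\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sgrad}{sgrad}

\begin{document}
\title{Least unsharpness and the emergence of symplectic structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a topologically non-trivial quantum measurement with noise $\hbar$ on a closed Riemannian $2d$-manifold needs, as $\hbar\to0$, a Hilbert space of dimension at least $\Vol/(2\pi\hbar)^d$. The bound is attained if and only if the metric is almost-K\"ahler, and the measurements attaining it are quantizations of a compatible symplectic form.
\end{abstract}

\tableofcontents

\section{Introduction}

Call a Riemannian metric $g$ \emph{almost-K\"ahler} if $g=\om(\cdot,J\cdot)$ for some symplectic form $\om$ and some almost complex structure $J$. Ioos, Kazhdan and Polterovich \cite{IKP} found a quantum-mechanical origin for such metrics. They fix a closed symplectic manifold, read off a metric from the noise of each of its Berezin-Toeplitz quantizations, and show that this metric has the least volume exactly when it is compatible with $\om$. Their \emph{least unsharpness principle} thus accounts for $J$, once $\om$ is given and the correspondence principle is assumed. The purpose of this paper is to show that a principle of this kind accounts for $\om$ and for the correspondence principle as well.

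We start from a closed oriented Riemannian manifold $(M,g)$ of dimension $2d$, with no further structure. A quantum measurement with outcomes in $M$ is a positive operator valued measure (POVM) $\Ga$ acting on a finite-dimensional Hilbert space $H$. We attach two numbers to it. The \emph{unsharpness} $\hbar(\Ga)$ is the largest noise of a $1$-Lipschitz matrix-valued observable. The \emph{degree} $\deg\Ga$ is an integer, a Bott index, which vanishes for sharp measurements. We then ask how small the unsharpness of a measurement of non-zero degree can be for a given size of $H$.

Our main result, Theorem \ref{thm-main}, states that
\begin{equation}\label{eq-intro}
\big(2\pi\hbar(\Ga)\big)^d\,\dim H\;\geq\;(1-o(1))\,|\deg\Ga|\,\Vol(M,g)\qquad\text{as }\hbar(\Ga)\to0\;,
\end{equation}
and that the left hand side can tend to $\Vol(M,g)$ \emph{if and only if $g$ is almost-K\"ahler}. Moreover, every sequence of measurements for which this happens singles out, along a subsequence, a smooth symplectic form $\om$, and the operators $T(f)=\int f\,d\Ga$ obey Dirac's rule
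$$[T(f),T(h)]=i\hbar\,T(\{f,h\})+o(\hbar)\;,\qquad \hbar=\hbar(\Ga)\;,$$
in the normalized Hilbert-Schmidt norm. In particular, a closed manifold is symplectic if and only if it carries optimal measurements for some metric. No commutation relation, asymptotic expansion or symbolic calculus is assumed.

The inequality \eqref{eq-intro} comes from a version of Wirtinger's inequality for matrices with non-commuting entries (Section \ref{sec-wirt}). Most of the work concerns the case of equality (Section \ref{sec-rigid}). Algebra alone yields only a probability distribution on the orthogonal complex structures at each point. It could describe a mixture of several structures, or one structure oscillating at some scale between $\sqrt\hbar$ and $1$. We exclude oscillations by elliptic estimates, and mixtures by counting states with the Stone-von Neumann theorem. Mixtures do occur when the degree is allowed to grow, as the case study of $S^4$ in Section \ref{sec-sphere} shows.

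Let us indicate the relation to earlier work. Selecting quantizations by least uncertainty was proposed by Gerstenhaber \cite{G}, and the closest result to ours is \cite[Theorem 4.1]{IKP}; see Remark \ref{rem-IKP}. The recovery of geometry from abstract quantizations is studied in \cite{IKP2} and, in the physics literature, in \cite{IMM}; both take Dirac's rule as a hypothesis. For Bloch bands, Chern numbers are bounded in terms of the quantum metric, with equality related to K\"ahler geometry; see \cite{MO} for dimension two, and \cite{ZPYW,Pal} for higher dimensions and the use of calibrations. Those results concern smooth families of projectors on a parameter space. Our trace formula for the degree is an instance of Connes' Chern character \cite{Co}, used for $S^2$ by Hastings and Loring \cite{HL}. The optimal examples are the spin$^c$ quantizations of \cite{BU,MM}, which extend the K\"ahler quantizations of \cite{BMS}. The conservation laws in Section \ref{sec-rigid} are modeled on the currents of matrix theory \cite{OO}, and the way we use them follows the proof of Reshetnyak's rigidity theorem by harmonic approximation \cite{FJM}.

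\section{Unsharpness and degree of a measurement}\label{sec-def}

Throughout, $(M,g)$ is a closed connected oriented Riemannian manifold of dimension $2d\geq2$, with volume measure $dv$. The symbol $\|\cdot\|$ denotes the operator norm of an operator and the uniform norm of a function.

A \emph{POVM} on $M$ is a Borel measure $\Ga$ with values in the non-negative operators on a finite-dimensional Hilbert space $H$, with $\Ga(M)=1$. We put $T(f)=\int f\,d\Ga$, and apply $T$ entrywise to matrix-valued functions $F$. The \emph{noise operator} of $F$ is
$$\Delta(F):=T(F^*F)-T(F)^*T(F)\geq0\;.$$
For smooth $F$ set
$$\|dF\|^2:=\max_{y\in M}\Big\|\sum_{a=1}^{2d}(e_aF)^*(e_aF)\Big\|\;,$$
where $e_1,\dots,e_{2d}$ is an orthonormal basis of $T_yM$.

\begin{defin}
The \emph{unsharpness} of $\Ga$ is
$$\hbar(\Ga):=\sup\big\{\|\Delta(F)\|\;:\;\|dF\|\leq1\big\}\;,$$
where $F$ runs over smooth functions with values in square matrices of any size. The \emph{Planck volume} of $\Ga$ is $\cV(\Ga):=(2\pi\hbar(\Ga))^d\dim H$.
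\end{defin}

Allowing matrix values means that the system may be coupled to an auxiliary one, as is customary for norms of quantum channels. We return to this point in Section \ref{subsec-scalar}.

A projector valued measure has no noise at all, so a lower bound requires a topological condition. Let $\gamma_0,\dots,\gamma_{2d}$ be anticommuting Hermitian involutions of $\C^{2^d}$ with $\gamma_0\cdots\gamma_{2d}=i^d$. Fix a smooth map $u:M\to S^{2d}\subset\R^{2d+1}$ of degree one, and write $\gamma\cdot u=\sum u_\alpha\gamma_\alpha$. Since $(\gamma\cdot u)^2=1$,
\begin{equation}\label{eq-s}
1-T(\gamma\cdot u)^2=\Delta(\gamma\cdot u)\;,
\end{equation}
so that $T(\gamma\cdot u)$ is invertible when $\hbar(\Ga)$ is small.

\begin{defin}
The \emph{degree} $\deg\Ga\in\mathbb Z$ is half the signature of the Hermitian operator $T(\gamma\cdot u)$. We call $\Ga$ \emph{essential} if $\deg\Ga\neq0$.
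\end{defin}

By Hopf's theorem any two choices of $u$ are homotopic, so they give the same degree once the noise is small enough. Reversing the orientation replaces $u$ by $-u$ and changes the sign of the degree. Projector valued measures have degree zero. Hence an essential POVM cannot be deformed into a sharp one through POVMs of small noise.

\section{The least unsharpness principle on a Riemannian manifold}\label{sec-main}

Define the \emph{least Planck volume} of $(M,g)$ by
$$\cV(M,g):=\lim_{\epsilon\to0}\;\inf\big\{\cV(\Ga)\;:\;\hbar(\Ga)<\epsilon,\ \Ga\text{ essential}\big\}\;.$$
A sequence of essential POVMs $\Ga_k$ is \emph{optimal} if $\hbar(\Ga_k)\to0$ and $\cV(\Ga_k)\to\Vol(M,g)$. We write $\|A\|_2^2=\tr(A^*A)/\dim H$, and use the sign convention of \cite{IKP} for the Poisson bracket, so that $\{f,h\}=-\om(\nabla f,\nabla h)$ for a compatible metric.

\begin{thm}\label{thm-main}
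Let $(M,g)$ be a closed connected oriented Riemannian manifold of dimension $2d$.
\begin{itemize}
\item[\textup{(I)}] We have $\Vol(M,g)\leq\cV(M,g)<\infty$. More precisely, every sequence of essential POVMs with $\hbar(\Ga_k)\to0$ satisfies
$$\liminf_{k\to\infty}\frac{\cV(\Ga_k)}{|\deg\Ga_k|}\geq\Vol(M,g)\;.$$
\item[\textup{(II)}] $\cV(M,g)=\Vol(M,g)$ if and only if $g$ is almost-K\"ahler.
\item[\textup{(III)}] Let $\Ga_k$ be an optimal sequence, and put $\hbar_k=\hbar(\Ga_k)$. There exist a smooth symplectic form $\om$ compatible with $g$ and a subsequence along which, for all real $f,h\in C^\infty(M)$,
\begin{gather}
\|T_k(f)\|\to\|f\|\;,\qquad(2\pi\hbar_k)^d\,\tr T_k(f)\to\int_Mf\,dv\;,\label{eq-P1P4}\\
\big\|T_k(f)T_k(h)-T_k(fh)-\hbar_kT_k(c(f,h))\big\|_2=o(\hbar_k)\;,\label{eq-P3}
\end{gather}
where $c(f,h)=-\frac12\,g(\nabla f,\nabla h)+\frac i2\{f,h\}$.
\end{itemize}
\end{thm}

Item (I) and the construction in (II) are proved in Section \ref{sec-proofs}. Item (III), which gives the other half of (II), is proved in Section \ref{sec-rigid}. The class $[\om]$ is subject to no integrality condition.

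\begin{cor}\label{cor-symp}
A closed connected oriented manifold of even dimension admits a symplectic form if and only if it carries an optimal sequence of measurements for some Riemannian metric.
\end{cor}

\begin{rem}
Formulas \eqref{eq-P1P4} and \eqref{eq-P3} are leading order forms of the norm, trace, bracket and quasi-multiplicativity axioms of \cite{IKP}. The norm in \eqref{eq-P3} cannot be replaced by the operator norm. Indeed, replacing $T_k(f)$ by $T_k(f)\oplus f(y_0)$ preserves optimality, while all commutators vanish on the new summand.
\end{rem}

The proofs of the lower bound and of (III) apply to any sequence of POVMs and any positive numbers $\hbar_k\to0$ such that
\begin{equation}\label{eq-U}
\limsup_{k\to\infty}\;\hbar_k^{-1}\|\Delta_k(F)\|\leq\|dF\|^2\quad\text{for each smooth matrix-valued }F\;,\tag{U}
\end{equation}
with $(2\pi\hbar_k)^d\dim H_k$ in place of $\cV(\Ga_k)$.

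\begin{rem}\label{rem-IKP}
Consider a Berezin-Toeplitz quantization of $(M,\om)$ in the sense of \cite{IKP}, with unsharpness metric $G$, and define $g$ by $|df|_g^2=G(\sgrad f,\sgrad f)$. Its cocycle satisfies $-c(\bar f,f)\geq0$ and $-c(\bar f,f)-c(f,\bar f)=|df|_g^2$ for complex $f$, which gives \eqref{eq-U}. Formula \eqref{eq-density} below shows that its degree is $\pm1$. Thus (I) reads $\Vol(M,g)\leq\Vol(M,\om)$. The symplectic volume form is the geometric mean of those of $g$ and $G$, so Cauchy-Schwarz returns the inequality $\Vol(M,G)\geq\Vol(M,\om)$ of \cite{IKP}.
\end{rem}

\section{A non-commutative Wirtinger inequality}\label{sec-wirt}

For a $2d\times2d$ matrix $W$ with entries in a unital $C^*$-algebra $\cA$, put
$$\Pf W:=\frac1{2^dd!}\sum_{\sigma\in S_{2d}}\sgn(\sigma)\,W_{\sigma(1)\sigma(2)}\cdots W_{\sigma(2d-1)\sigma(2d)}\;.$$

\begin{lemma}\label{lem-wirt}
If $\|W\|\leq1$, then $\|\Pf W\|\leq1$. If in addition $W^*=-W$ and $\Pf W=1$, then the entries of $W$ are self-adjoint and commute with each other, $W_{ab}=-W_{ba}$, and $W^2=-1$.
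\end{lemma}

\begin{proof}
Let $\cA$ act faithfully on a Hilbert space $\cH$. Let $\theta_a$ be the standard basis of $\C^{2d}$, and $\varepsilon_a$ the exterior multiplication by $\theta_a$ on $\Lambda=\Lambda\C^{2d}$. The operator $\mathsf w=\sum\varepsilon_a\varepsilon_b\otimes W_{ab}$ satisfies
$$\mathsf w^d(1\otimes\psi)=2^dd!\;\theta_1\wedge\dots\wedge\theta_{2d}\otimes(\Pf W)\psi\;.$$
On $\Lambda^m\otimes\cH$ it factors as $\mathsf w=\mathsf R\,W\,\mathsf C$, where
$$\mathsf C\phi=(\varepsilon_b\phi)_b\in(\Lambda^{m+1}\otimes\cH)^{2d}\;,\qquad\mathsf R\big((\phi_a)_a\big)=\sum_a\varepsilon_a\phi_a\;.$$
Here $\mathsf C^*\mathsf C=2d-m$ and $\mathsf R\mathsf R^*=m+2$. The product of the numbers $\sqrt{(2d-m)(m+2)}$ over $m=0,2,\dots,2d-2$ equals $2^dd!$, and the inequality follows.

Suppose that $\Pf W=1$. Then, for every $\psi$ and at each of the $d$ stages, $W$ preserves the norm of the vector to which it is applied, and the result lies in the range of $\mathsf R^*$. This range consists of the alternating tensors.

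At the first stage we get $\sum_{a,b}\|W_{ab}\psi\|^2=2d\|\psi\|^2$. So the non-negative matrix $1-W^*W$ has zero diagonal, and it vanishes. We also get $W_{ab}=-W_{ba}$. Together with $W^*=-W$, this gives $W_{ab}^*=W_{ab}$ and $W^2=-1$, and finishes the case $d=1$.

For $d\geq2$, view $W$ as a bilinear form on $\R^{2d}$. The second stage shows that
$$W(a,b)W(c,e)+W(a,c)W(e,b)+W(a,e)W(b,c)$$
is alternating in the vectors $a,b,c,e$. Taking $b=a$ gives $[W(a,e),W(a,c)]=0$. Hence the form $[W(a,b),W(c,e)]$ is alternating too. It is therefore invariant under the exchange of the pairs $(a,b)$ and $(c,e)$, which is an even permutation. Being a commutator, it also changes sign under this exchange, so it is zero.
\end{proof}

\section{Proof of the main Theorem}\label{sec-proofs}

\subsection{The lower bound}\label{subsec-lower}

Let $\Ga_k$ satisfy \eqref{eq-U}. We usually drop the index $k$, and write $n=\dim H$ and $\tau=n^{-1}\tr$. Embed $M$ isometrically in $\R^N$, with coordinates $x_1,\dots,x_N$ and Euclidean distance $|x-y|$. Let $p(y)$ be the orthogonal projector onto $T_yM$, and let $f_j$ denote the components of $\nabla f$ in $\R^N$.

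By Naimark's theorem, $T(f)=\iota^*f\iota$ for an isometry $\iota$ of $H$ into a Hilbert space $\cK$ carrying a representation of $C(M)$. Put $P=\iota\iota^*$ and
$$Z(f):=\hbar^{-1/2}\big(f\iota-\iota T(f)\big)=\hbar^{-1/2}[f,P]\,\iota\;,\qquad Z_j:=Z(x_j)\;.$$
Then
\begin{gather}
\hbar\,Z(f)^*Z(h)=T(\bar fh)-T(\bar f)T(h)\;,\label{eq-ZZ}\\
Z(fh)=fZ(h)+Z(f)T(h)-\sqrt\hbar\;\iota Z(\bar f)^*Z(h)\;.\label{eq-leib}
\end{gather}
By \eqref{eq-U}, $\limsup\|Z(f)\|\leq\|df\|$, and $[f,P]=\bigo(\sqrt\hbar)$. The matrix $F$ with first row $(x_1,\dots,x_N)$ and all other rows zero has $\|dF\|^2=\|p\|=1$. Therefore
\begin{equation}\label{eq-row}
\limsup\big\|(Z_1,\dots,Z_N):H^N\to\cK\big\|\leq1\;.
\end{equation}

\medskip\noindent
{\sc Step 1 (Trace formula for the degree):} Put $s=T(\gamma\cdot u)$. By \eqref{eq-s}, $1-s^2=\hbar\sum\gamma_\alpha\gamma_{\alpha'}\otimes Z(u_\alpha)^*Z(u_{\alpha'})$, and
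$$2\deg\Ga=\tr\big(s|s|^{-1}\big)=\sum_{m\geq0}\binom{2m}m4^{-m}\,\tr\big(s(1-s^2)^m\big)\;.$$
A product of an odd number of the $\gamma_\alpha$ is traceless unless all of them occur. So the terms with $m<d$ vanish, while those with $m>d$ add up to $\bigo(n\hbar^{d+1})$. Using $|S^{2d}|=2^{2d+1}\pi^dd!/(2d)!$ for the volume of the unit sphere, we obtain
\begin{multline}\label{eq-deg}
\frac{\deg\Ga}{(2\pi\hbar)^dn}=\frac{i^d}{d!\,|S^{2d}|}\sum_{\sigma}\sgn(\sigma)\,\tau\Big(T(u_{\sigma(0)})\prod_{m=1}^dZ(u_{\sigma(2m-1)})^*Z(u_{\sigma(2m)})\Big)\\+\bigo(\hbar)\;,
\end{multline}
where $\sigma$ runs over the permutations of $\{0,\dots,2d\}$. Only the bounds $Z(f)=\bigo(1)$ were used.

\medskip\noindent
{\sc Step 2 (The local part of the noise):} Take limits along a free ultrafilter on $\N$, and let $\rho$ be the limit of the left hand side of \eqref{eq-deg}. Since the ultrafilter is arbitrary, it suffices to prove that $|\rho|\Vol(M,g)\leq1$.

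Let $\cA$ be the algebra of norm-bounded sequences $A_k\in\End(H_k)$ modulo those with $\lim\|A_k\|_2=0$. It is a von Neumann algebra with a faithful normal tracial state, again denoted by $\tau$ \cite[Appendix A]{BO}. The maps $T_k$ induce a $*$-homomorphism $C(M)\to\cA$, which extends to bounded Borel functions and which we omit from the notation.

Similarly, let $\cE$ be the Hilbert space obtained from the norm-bounded sequences $K_k:H_k\to\cK_k$ and the seminorm $\lim\|K_k\|_2$. The left and right actions of $C(M)$ on $\cE$ commute. So bounded Borel functions of $(x,y)\in M\times M$ act on $\cE$, with $x$ standing for the left action and $y$ for the right one. By \eqref{eq-leib}, in $\cE$ we have $Z(fh)=f(x)Z(h)+h(y)Z(f)$, and by symmetry
\begin{equation}\label{eq-sym}
\big(h(x)-h(y)\big)Z(f)=\big(f(x)-f(y)\big)Z(h)\;.
\end{equation}
Put $Z^0(f):=\mathbf 1_{\{x=y\}}Z(f)$. On these vectors the two actions agree, and
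\begin{equation}\label{eq-chain0}
Z^0(f)=\sum_jZ^0(x_j)\,f_j\;.
\end{equation}
Indeed, the Leibniz rule gives the chain rule for polynomials in $x_1,\dots,x_N$. Now approximate in $C^1$, by polynomials, an extension of $f$ with vanishing normal derivatives.

We claim that the limit of \eqref{eq-deg} remains true with $Z^0$ in place of $Z$. Let $\nu$ be the uniform probability measure on a ball about $0$ in $\R^N$, and set
$$P^\xi=e^{i\xi\cdot x}Pe^{-i\xi\cdot x}=P+\bigo(\sqrt\hbar)\;,\qquad\bar P=\int P^\xi\,d\nu(\xi)\;.$$
Then $\bar P-\bar P^2=\int(P^\xi-\bar P)^2d\nu=\bigo(\hbar)$. Hence there is a projector $P'=\bar P+\bigo(\hbar)$, and an isometry $\iota'=\iota+\bigo(\sqrt\hbar)$ of $H$ onto its range. The POVM given by $T'(f)=\iota'^*f\iota'=T(f)+o(1)$ has the same degree as $\Ga$ for large $k$. In the operator norm,
$$Z'(f)=\hbar^{-1/2}[f,\bar P]\,\iota+o(1)=\int e^{i\xi\cdot x}Z(f)\,T(e^{-i\xi\cdot x})\,d\nu(\xi)+o(1)\;.$$
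Thus $Z'$ obeys the same asymptotic norm bounds as $Z$, including \eqref{eq-row}, and $Z'(f)=\hat\nu(x-y)Z(f)$ in $\cE$. As the radius of the ball grows, $\hat\nu(x-y)$ tends boundedly to $\mathbf 1_{\{x=y\}}$, so $Z'(f)\to Z^0(f)$. Because of the uniform norm bounds, the products $Z'(f)^*Z'(h)$ converge in $\|\cdot\|_2$ to elements of $\cA$, which we denote by $Z^0(f)^*Z^0(h)$. Applying \eqref{eq-deg} to $T'$ and passing to the limit proves the claim.

\medskip\noindent
{\sc Step 3 (Applying Wirtinger's inequality):} The elements $Q_{jl}:=Z^0(x_j)^*Z^0(x_l)$ of $\cA$ commute with all functions, since the two actions agree on $Z^0$. By \eqref{eq-row} and \eqref{eq-chain0}, the matrix $Q$ satisfies $0\leq Q\leq1$ and $Q=pQp$. Choose a Borel oriented orthonormal frame of $TM$, viewed as an $N\times2d$ matrix function $e$, and put
$$W:=i\,\big(2\,e^tQe-1\big)\;.$$
Then $W^*=-W$ and $\|W\|\leq1$. Substituting \eqref{eq-chain0} into \eqref{eq-deg} gives
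$$\rho=\tau(\mathrm j_u\Pf W)\;,$$
where $\mathrm j_u$ is the Jacobian of $u$ divided by $|S^{2d}|$.

This holds for every $u$ of degree one. Fix a smooth rotationally symmetric map $w:\R^{2d}\to S^{2d}$ of degree one which is constant outside the unit ball, and let $u^y=w\circ(\epsilon^{-1}\exp_y^{-1})$, extended by a constant. For continuous $f$, the functions $\int f(y)\,\mathrm j_{u^y}\,dv(y)$ converge uniformly to $f$ as $\epsilon\to0$. It follows that
\begin{equation}\label{eq-density}
\tau(f\Pf W)=\rho\int_Mf\,dv\qquad\text{for all }f\in C(M)\;.
\end{equation}
Taking $f=1$, Lemma \ref{lem-wirt} gives $|\rho|\Vol(M,g)\leq1$. \qed

\subsection{Construction of essential measurements}

\begin{prop}\label{prop-constr}
Let $(X,\om,J)$ be a closed almost-K\"ahler manifold of dimension $2d'$, and let $\pi:X\to M$ be smooth and $1$-Lipschitz. Let $L_k$ be Hermitian line bundles on $X$ with connections of curvature $-ik\om+\bigo(1)$. Then for large $k$ there are POVMs $\Ga_k$ on $M$ with
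\begin{gather*}
\hbar(\Ga_k)\leq\frac{1+o(1)}k\;,\qquad\dim H_k=(1+o(1))\Big(\frac k{2\pi}\Big)^{d'}\Vol(X)\;,\\
\deg\Ga_k=\pm\int_{\pi^{-1}(y)}e^{c_1(L_k)}\,\mathrm{Td}(X)\;,
\end{gather*}
where $y$ is a regular value of $\pi$.
\end{prop}

Such bundles always exist, since $k[\om]/2\pi$ lies at bounded distance from the integral lattice in $H^2(X,\R)$.

\begin{proof}
For a fixed Hermitian bundle $E$ with connection, let $D^E$ be the spin$^c$ Dirac operator on $\Lambda^{0,*}\otimes L_k\otimes E$, and let $\mathsf N$ be the form degree. We recall the spectral gap estimate of \cite{BU,MM}. The Lichnerowicz formula reads $(D^E)^2=\nabla^*\nabla+k(2\mathsf N-d')+\bigo(1)$, and integrating $|\nabla^{0,1}\psi|^2\geq0$ by parts gives $\nabla^*\nabla\geq kd'-C$. Both use only that the curvature of $L_k\otimes E$ is $-ik\om+\bigo(1)$. Thus
\begin{equation}\label{eq-gap}
(D^E)^2\geq2k\mathsf N-C\;.
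\end{equation}
Since $D^E$ exchanges even and odd forms, the non-zero spectrum of $(D^E)^2$ lies in $[2k-C,\infty)$, and $\dim\ker D^E=\int_X\mathrm{ch}(E)\,e^{c_1(L_k)}\mathrm{Td}(X)$ by the index theorem.

Let $D$ be the operator for the trivial line bundle $E$, let $P$ be the projector onto $H_k=\ker D$, and put $T(f)=P(f\circ\pi)P$. The dimension is as stated.

Let $F$ be the pull-back of a matrix function on $M$ with $\|dF\|\leq1$. The same bound holds on $X$, because $\pi$ is $1$-Lipschitz. For a unit column vector $\psi$ with entries in $H_k$,
$$\langle\Delta(F)\psi,\psi\rangle=\|(1-P)F\psi\|^2\leq\frac{\|D(F\psi)\|^2}{2k-C}=\frac{\|\sum_a\mathsf c(e_a)(e_aF)\psi\|^2}{2k-C}\;,$$
where $\mathsf c$ is Clifford multiplication. By \eqref{eq-gap}, $\psi$ differs from its degree zero component by $\bigo(k^{-1/2})$ in $L^2$. The Gram matrix of the spinors $\mathsf c(e_a)1$ has eigenvalues $0$ and $2$. So the last numerator is at most $2+\bigo(k^{-1/2})$, uniformly in $F$, which bounds $\hbar(\Ga_k)$.

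Finally, let $E_\pm$ be the eigenbundles of $\gamma\cdot(u\circ\pi)$. The operators $D\otimes1$ and $D^{E_+}\oplus D^{E_-}$ differ by $\bigo(1)$, so the projectors onto their kernels differ by $\bigo(k^{-1/2})$. Hence $2\deg\Ga_k=\dim\ker D^{E_+}-\dim\ker D^{E_-}$. By Bott's theorem, $\mathrm{ch}(E_+)-\mathrm{ch}(E_-)$ is twice the pull-back of a generator of $H^{2d}(S^{2d},\mathbb Z)$, and the degree formula follows.
\end{proof}

\noindent
{\sc Proof of (I):} The lower bound was proved in Section \ref{subsec-lower}. By Fine and Panov \cite{FP}, every closed oriented manifold of even dimension receives a map of positive degree from a closed symplectic manifold of the same dimension. Choose a compatible metric on the latter, and rescale it together with the symplectic form so that the map becomes $1$-Lipschitz. Proposition \ref{prop-constr} then shows that $\cV(M,g)<\infty$. \qed

\medskip\noindent
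{\sc Proof of (II):} If $g$ is almost-K\"ahler, apply Proposition \ref{prop-constr} to the identity map. Conversely, if $\cV(M,g)=\Vol(M,g)$, then an optimal sequence exists, and $g$ is almost-K\"ahler by item (III), proved in Section \ref{sec-rigid}. \qed

\section{Case study: dimension four}\label{sec-sphere}

The sphere $S^4$ has no symplectic form, so Theorem \ref{thm-main} gives
$$\Vol(S^4,g)<\cV(S^4,g)<\infty$$
for every metric $g$. Nevertheless, on the round sphere the bound in (I) is attained by measurements of growing degree.

\begin{exam}\label{exam-twistor}
Give $\C P^3$ the Fubini-Study metric in which lines have area $2\pi$. The twistor map $\pi:\C P^3\to S^4$ is a Riemannian submersion onto a round sphere, and its fibers are lines. Hence $\Vol(\C P^3)=2\pi\Vol(S^4)$. Proposition \ref{prop-constr} with $L_k=\mathcal O(k)$ produces POVMs with $|\deg\Ga_k|=k+2$ and
$$\cV(\Ga_k)\leq(1+o(1))\,k\,\Vol(S^4)\;.$$
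So $\cV(\Ga_k)/|\deg\Ga_k|\to\Vol(S^4)$. This is the fuzzy four-sphere of \cite{GKP}. At each point it mixes all orthogonal complex structures of one orientation.
\end{exam}

Optimality also depends on the smooth structure. The manifolds $K3\,\#\,\overline{\C P^2}$ and $3\C P^2\,\#\,20\overline{\C P^2}$ are homeomorphic by Freedman's theorem. The first is K\"ahler, and the second has no symplectic form, for either orientation, by \cite{Ta}. By Corollary \ref{cor-symp}, the first carries optimal measurements, while the second carries none for any metric.

\section{Optimal measurements are quantizations}\label{sec-rigid}

In this section we prove Theorem \ref{thm-main}\,(III). We keep the notation of Section \ref{subsec-lower}, and assume that $\deg\Ga_k\neq0$ and $(2\pi\hbar)^dn\to\Vol(M,g)$. By the lower bound, $|\deg\Ga_k|=1$ for large $k$. Passing to a subsequence and choosing the orientation, we may assume that $\deg\Ga_k=1$.

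\medskip\noindent
{\sc Step 1 (The noise is local):} We have $\rho=1/\Vol(M,g)$, so $\tau(\Pf W)=1$. Since $\Pf W$ is a contraction and $\tau$ is faithful, $\Pf W=1$. Put $B:=eWe^t$, so that
$$Q=\tfrac12(p-iB)\;.$$
By Lemma \ref{lem-wirt}, the entries of $B$ are self-adjoint and commute, $B^2=-p$, and $Q$ is a projector.

Let $\cZ$ be the compact space of pairs $z=(y,b)$, where $y\in M$ and $b$ is a real antisymmetric $N\times N$ matrix with $b^2=-p(y)$ and with Pfaffian $1$ on $T_yM$. The homomorphism $C(M)\to\cA$ extends to $C(\cZ)$ by $b_{jl}\mapsto B_{jl}$. So $\tau$ defines a probability measure $\mu$ on $\cZ$, and each vector of $\cE$ has a spectral measure on $M\times\cZ$.

We claim that $Z=Z^0$. Let $\lambda$ be the sum of the spectral measures of the $Z_j$, restricted to $\{x\neq y\}$. Its projection to $\cZ$ is at most $N\mu$, so $\lambda=\int\lambda_z\,d\mu(z)$ for measures $\lambda_z$ on $M\setminus\{y\}$. By \eqref{eq-sym}, the spectral measure of $Z(f)-Z^0(f)$ is $|f(x)-f(y)|^2|x-y|^{-2}\lambda$. For complex $f$ with $\|df\|\leq1$, the inequality $Z(f)^*Z(f)\leq1$ therefore gives
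\begin{equation}\label{eq-jump}
\tfrac12\sum_{j,l}\overline{f_j(y)}\,\big(p(y)-ib\big)_{jl}\,f_l(y)+\int\frac{|f(x)-f(y)|^2}{|x-y|^2}\,d\lambda_z(x)\leq1
\end{equation}
for $\mu$-almost every $z$. By separability of $C^1(M)$, almost every $z$ satisfies \eqref{eq-jump} for all such $f$ at once.

Fix such a $z$, and a function $h$ with $\|dh\|\leq1$ vanishing near $y$. The matrix $\frac12(p(y)-ib)$ is a non-zero projector in $T_yM\otimes\C$. Multiplying a linear function in normal coordinates by a logarithmic cut-off, we find for each $\epsilon>0$ a function $f$, supported away from the support of $h$, with $f(y)=0$ and $\|df\|\leq1$, for which the first term of \eqref{eq-jump} exceeds $1-\epsilon$. Applying \eqref{eq-jump} to $f+h$ gives $\int|h(x)|^2|x-y|^{-2}d\lambda_z\leq\epsilon$. Thus $\lambda_z=0$, and the claim follows.

From now on we work with the Hermitian matrices
$$Y_j:=\hbar^{-1/2}T(x_j)\;,\qquad B_{jl}:=-i[Y_j,Y_l]=i(Z_j^*Z_l-Z_l^*Z_j)\;.$$
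The $B_{jl}$ are bounded in norm, and by the claim they represent the elements of $\cA$ with the same name. Let $\theta_j$ be the standard basis of $\C^N$ and $\varepsilon_j=\theta_j\wedge\cdot$. Put
$$\Om=\tfrac12\sum B_{jl}\,\theta_j\wedge\theta_l\;,\qquad\Om_m=\Om^m/m!\in\End(H)\otimes\Lambda^{2m}\C^N\;.$$
The coefficient $\Om_{j_1\dots j_{2m}}$ of $\Om_m$ is the Pfaffian of the matrix $(B_{j_aj_b})$. Let $*$ be the smooth function on $M$ with values in $\End(\Lambda\C^N)$ given by tangential projection followed by the Hodge star. On even forms, $\varepsilon_j^*\,*=*\,\varepsilon_j$.

Write $A\approx A'$ if $\|A-A'\|_2\to0$. Countably many ultrafilter limits become ordinary limits on a suitable subsequence. By separability and \eqref{eq-U}, we may thus assume the following for every fixed smooth $f$:
\begin{gather}
(2\pi\hbar)^d\tr T(f)\to\textstyle\int f\,dv\;,\qquad\tau\big(T(f)B_{jl}\big)\text{ converges}\;,\label{eq-E1}\\
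Z(f)\approx\textstyle\sum_jZ_jT(f_j)\;,\qquad Z_j^*Z_l\approx\frac12\big(T(p_{jl})-iB_{jl}\big)\;,\label{eq-E2}\\
Z_l\approx-i\textstyle\sum_jZ_jB_{jl}\;,\label{eq-E3}\\
[B_{jl},T(f)]\approx0\;,\qquad[B_{jl},B_{j'l'}]\approx0\;,\qquad B^2\approx-T(p)\;,\label{eq-E4}\\
\Om_m\approx T(*)\,\Om_{d-m}\;,\qquad0\leq m\leq d\;.\label{eq-E5}
\end{gather}
The first limit is \eqref{eq-density}. Relation \eqref{eq-E3} holds because the row $(Z_j)$ is fixed by right multiplication by the projector $Q$ and by $p$. Relation \eqref{eq-E5} comes from an identity on $\cZ$.

\medskip\noindent
{\sc Step 2 (Elliptic estimates at the scale $\sqrt\hbar$):} We use the following observation twice. Let $\delta_1,\dots,\delta_N$ be bounded self-adjoint operators with $\|[\delta_j,\delta_l]\|\leq C_0$, and let $\sL=\sum\delta_j^2$. Then $\|\delta_j(1+\sL)^{-1/2}\|\leq1$, and
\begin{equation}\label{eq-ell}
\|\delta_j\delta_l(1+\sL)^{-1}\|\leq C(C_0,N)\;.
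\end{equation}
This follows by Cauchy-Schwarz from the identity
$$\sum_{j,l}\|\delta_j\delta_l\phi\|^2=\|\sL\phi\|^2+\sum_{j,l}\big\langle\delta_j\delta_l\phi,[\delta_j,\delta_l]\phi\big\rangle+\sum_{j,l}\big\langle[\delta_l,\delta_j]\delta_l\phi,\delta_j\phi\big\rangle\;.$$

First take $\delta_j=[Y_j,\cdot\,]$ on $\End(H)\otimes\Lambda\C^N$ with the norm $\|\cdot\|_2$, so that $[\delta_j,\delta_l]=i[B_{jl},\cdot\,]$. The operator $\sd=\sum\varepsilon_j\delta_j$ satisfies
$$\sd\sd^*+\sd^*\sd=\sL+\sum\varepsilon_j\varepsilon_l^*\,[\delta_j,\delta_l]\;.$$
By \eqref{eq-E4}, the last sum applied to $\Om$ tends to zero. The Jacobi identity says that $\sd\Om=0$, whence $\sd\Om_{d-1}=0$. Since $\delta_jT(f)=\bigo(\sqrt\hbar)$, the element $\Om'=T(*)\Om_{d-1}$ satisfies $\sd^*\Om'=\bigo(\sqrt\hbar)$. For $\tilde\Om=(1+\sL)^{-1}\Om$ we obtain
\begin{align*}
\|\Om-\tilde\Om\|_2^2+\sum_j\|\delta_j\tilde\Om\|_2^2=\langle\sL\Om,\tilde\Om\rangle&=\langle\sd^*\Om,\sd^*\tilde\Om\rangle+o(1)\\&=\langle\Om-\Om',\sd\sd^*\tilde\Om\rangle+o(1)\;,
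\end{align*}
which tends to zero by \eqref{eq-E5} and \eqref{eq-ell}. Thus the coefficients $\tilde B_{jl}=-\tilde B_{lj}$ of $\tilde\Om$ satisfy
\begin{equation}\label{eq-par}
B_{jl}\approx\tilde B_{jl}\;,\qquad[Y_{j'},\tilde B_{jl}]\approx0\;.
\end{equation}

Next take the operators $\partial_jK=\hbar^{-1/2}x_jK-KY_j$ on the space of maps $K:H\to\cK$, and put $\sL'=\sum\partial_j^2$. We have
$$[\partial_j,\partial_l]K=-iKB_{jl}\;,\qquad\partial_j(KA)=(\partial_jK)A+K[Y_j,A]\;,\qquad\partial_j\iota=Z_j\;.$$
By \eqref{eq-E3} and \eqref{eq-par}, $Z_l=-i\sum_jZ_j\tilde B_{jl}+K_l$ with $K_l\approx0$. Applying $\partial_l$ and summing, we find
$$\sL'\iota=-\frac i2\sum_{j,l}\big([\partial_l,\partial_j]\iota\big)\tilde B_{jl}-i\sum_{j,l}Z_j[Y_l,\tilde B_{jl}]+\sum_l\partial_lK_l\;.$$
So $(1+\sL')\iota=K_0+\sum\partial_lK_l$ with $\|K_0\|_2\leq C$. Put $\tilde Z_j=\partial_j(1+\sL')^{-1}K_0$. The operators $\partial_j(1+\sL')^{-1}\partial_l$ are contractions, and with \eqref{eq-ell} we get
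\begin{equation}\label{eq-H2}
Z_j\approx\tilde Z_j\;,\qquad\|\partial_l\tilde Z_j\|_2\leq C\;.
\end{equation}

\medskip\noindent
{\sc Step 3 (Conservation laws):} Bounded Borel functions on $M\times M$ act on the Hilbert-Schmidt operators on $\cK$, through left and right multiplication. We keep the normalization $\|K\|_2^2=\tr(K^*K)/n$. Let $\kappa$ be the spectral measure of $P$ for this action; it is the probability measure $\tau(d\Ga(x)\,d\Ga(y))$. The operator
$$D_j:=\hbar^{-1/2}[x_j,P]=Z_j\iota^*-\iota Z_j^*$$
has spectral measure $\hbar^{-1}(x_j-y_j)^2\kappa$. Also,
$$\hbar^{-1/2}[x_l,\tilde Z_j\iota^*]=(\partial_l\tilde Z_j)\iota^*-\tilde Z_jZ_l^*$$
is bounded in $\|\cdot\|_2$. By \eqref{eq-H2} and Chebyshev's inequality,
\begin{equation}\label{eq-tight}
\int\frac{|x-y|^2}\hbar\,d\kappa\leq C\;,\qquad\limsup_{k\to\infty}\int_{|x-y|>R\sqrt\hbar}\frac{|x-y|^2}\hbar\,d\kappa\leq\frac C{R^2}\;.
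\end{equation}

Let now $f$ be a real function \emph{depending on $k$}, with
\begin{equation}\label{eq-slow}
\|f\|_{C^1}=\bigo(1)\;,\qquad\|f\|_{C^2}=o(\hbar^{-1/2})\;.
\end{equation}
The functions
$$f(x)-f(y)-\sum_j(x_j-y_j)f_j(y)\qquad\text{and}\qquad(x_l-y_l)\big(f_j(x)-f_j(y)\big)$$
are $\bigo(|x-y|)$ everywhere, and $o(|x-y|)$ on each set $\{|x-y|\leq R\sqrt\hbar\}$. So \eqref{eq-tight} gives $\hbar^{-1/2}[f,P]\approx\sum D_jf_j$ and $[f_j,D_l]\approx0$. It also gives $[f_j,P]\approx0$, whence $f_j\iota\approx\iota T(f_j)$. Multiplying by $\iota$, we get
$$Z(f)\approx\sum_jZ_jT(f_j)\;,\qquad f_jZ_l\approx Z_lT(f_j)\;.$$
Consequently, the $T(f_j)$ commute with the entries of $B$ up to $\approx$, and
\begin{equation}\label{eq-chain}
(i\hbar)^{-1}[T(f),T(x_l)]\approx\sum_jT(f_j)B_{jl}\;.
\end{equation}

The antisymmetrized product of $2m$ matrices $A_1,\dots,A_{2m}$ is traceless, because a cycle of even length is an odd permutation. This product equals $m!\,\Pf([A_a,A_b])$. Take for the $A_a$ the matrices $T(f),T(x_{l_2}),\dots,T(x_{l_{2m}})$, and divide by $(i\hbar)^m$. In each term only one factor involves $f$, and the others are bounded in norm. By \eqref{eq-chain},
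\begin{equation}\label{eq-cons}
\sum_j\tau\big(T(f_j)\,\Om_{j\,l_2\dots l_{2m}}\big)\to0\qquad\text{whenever \eqref{eq-slow} holds}\;.
\end{equation}

\medskip\noindent
{\sc Step 4 (Symbols converge to a harmonic form):} For $r>0$ put
$$\phi_y(x)=\big(1-|x-y|^2/r^2\big)_+^2\;,\qquad\mathsf a=\int_{\R^{2d}}(1-|\xi|^2)_+^4\,d\xi\;,$$
and define the \emph{symbol at scale $r$} of $A\in\End(H)$ by
$$\sigma_r(A)(y):=\frac{(2\pi\hbar)^d}{\mathsf a\,r^{2d}}\,\tr\big(T(\phi_y^2)A\big)\;.$$
Then
\begin{equation}\label{eq-dual}
\int h\,\sigma_r(A)\,dv=(2\pi\hbar)^d\,\tr\big(T(S_rh)A\big)\;,\quad S_rh:=\frac1{\mathsf a\,r^{2d}}\int\phi_y^2\,h(y)\,dv(y)\;.
\end{equation}
The mollifier $S_r$ is bounded on $C(M)$ uniformly in small $r$, and obeys the usual Friedrichs estimates
\begin{gather*}
\|S_rh-h\|+\|(S_rh)_j-S_r(h_j)\|\leq Cr\|h\|_{C^1}\;,\qquad\|S_rh\|_{C^2}\leq Cr^{-1}\|h\|_{C^1}\;,\\
\|S_r(fh)-fS_rh\|\leq Cr\|f\|_{C^1}\|h\|\;.
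\end{gather*}

Let $r=r_k\to0$ with $r/\sqrt\hbar\to\infty$. Testing \eqref{eq-dual} on bounded $h$, we see that $\|\sigma_r(A)\|_{L^1}\leq C\|A\|_2$, and that $\sigma_r(T(f)A)-f\sigma_r(A)\to0$ in $L^1$ for fixed smooth $f$ and norm-bounded $A$. Hence by \eqref{eq-E5},
$$\sigma_r(\Om_m)-*\,\sigma_r(\Om_{d-m})\to0\quad\text{in }L^1\;.$$
In particular, $\sigma_r(\Om_m)$ is $L^1$-close to its tangential part $\beta_m$, which we regard as a $2m$-form on $M$. Apply \eqref{eq-cons} to $f=S_rh$, where $h=h_k$ is any sequence bounded in $C^1$. We obtain
$$\int\big\langle\beta_m,\,dh\wedge dx_{l_2}\wedge\dots\wedge dx_{l_{2m}}\big\rangle\,dv\to0\;.$$
This says that $d^*\beta_m\to0$ in the norm of $(C^1)^*$. As $\beta_m-*\beta_{d-m}\to0$ in $L^1$, the same is true of $d\beta_m$.

Put $\mathsf D=d+d^*$. By Hahn-Banach, $\mathsf D\beta_m=\mu_0+\nabla^*\mu_1$ for tensor-valued measures $\mu_0,\mu_1$ whose total variations tend to zero. Let $\mathsf D^{-1}$ be the inverse of $\mathsf D$ on the complement of the harmonic forms, extended by zero. For $0<t\leq1$, the smoothing operators $e^{-t\mathsf D^2}\mathsf D^{-1}$ and $e^{-t\mathsf D^2}\mathsf D^{-1}\nabla^*$ form a bounded family of pseudodifferential operators of order zero. They are therefore uniformly of weak type $(1,1)$ \cite[Chapters I and VI]{St}. Applying them to $\mu_0,\mu_1$ and letting $t\to0$, we conclude that \emph{the difference between $\beta_m$ and its harmonic part tends to zero in measure}.

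The function $\beta_0=\sigma_r(1)$ is non-negative and its mean tends to $1$. So it converges to $1$ in measure, and hence in $L^1$. Since $|\sigma_r(B_{jl})|\leq C\sigma_r(1)$, the forms $\beta_1$ are equi-integrable. By \eqref{eq-E1} and \eqref{eq-dual}, their harmonic parts converge to a real harmonic $2$-form $\beta$ which does not depend on the choice of $r_k$. Viewing $\beta$ as a smooth antisymmetric $N\times N$ matrix function, we have proved that
\begin{equation}\label{eq-L1}
\sigma_r(1)\to1\;,\qquad\sigma_r(B_{jl})\to\beta_{jl}\qquad\text{in }L^1(M)\;.
\end{equation}
The next two steps show that $\beta^2=-p$ as a matrix.

\medskip\noindent
{\sc Step 5 (Choice of base points):} For fixed $R$ take $r=R\sqrt\hbar$, and put
$$\mathsf e_R(y):=|\sigma_r(1)(y)-1|+\sum_{j,l}|\sigma_r(B_{jl})(y)-\beta_{jl}(y)|+R^{-2d}\tr\Delta(\phi_y)\;.$$
We have
\begin{equation}\label{eq-eR}
\lim_{R\to\infty}\limsup_{k\to\infty}\int\mathsf e_R\,dv=0\;.
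\end{equation}
For the first two terms this follows by a diagonal argument, since \eqref{eq-L1} holds for every admissible $r_k$. For the third, note that
\begin{gather*}
\tr\Delta(\phi_y)=\frac n2\int|\phi_y(x)-\phi_y(x')|^2\,d\kappa(x,x')\;,\\
\int|\phi_y(x)-\phi_y(x')|^2\,dv(y)\leq Cr^{2d-2}|x-x'|^2\;.
\end{gather*}
By \eqref{eq-tight}, its integral is at most $C/R^2$.

Put $V(\xi)=e^{i\xi\cdot Y}$ for $\xi\in\R^N$. By \eqref{eq-par}, $[V(\xi),B_{jl}]\approx0$ uniformly for bounded $\xi$. Differentiating $V(-t\xi)Y_jV(t\xi)$ and $V(t\xi)V(t\eta)V(-t\xi-t\eta)$ in $t$, we deduce the second and third of the relations
\begin{equation}\label{eq-weyl}
\begin{gathered}
{}[V(\xi),B_{jl}]\approx0\;,\qquad V(\xi)^*Y_jV(\xi)-Y_j\approx-(B\xi)_j\;,\\
V(\xi)V(\eta)V(\xi+\eta)^*\approx e^{-\frac i2\sum B_{jl}\xi_j\eta_l}\;.
\end{gathered}
\end{equation}
Let $E$ run through the differences of the two sides in \eqref{eq-weyl}, for rational $\xi,\eta$, and in the last two relations of \eqref{eq-E4}. These are countably many norm-bounded sequences with $E\approx0$. Denoting by $U(y,r)$ the Euclidean ball, for each $R$ we have
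$$\int\tr\big(E\,\Ga(U(y,R\sqrt\hbar))\,E^*\big)\,dv(y)\leq CR^{2d}\hbar^dn\,\|E\|_2^2\to0\;.$$

Fix a non-empty open set $U\subset M$. By \eqref{eq-eR}, choose $R_q$, $q\geq1$, with $R_{q+1}\geq2R_q$ and $\limsup_k\int\mathsf e_{R_q}\,dv<4^{-q}\Vol(U)/2$. By Chebyshev's inequality and a diagonal argument, there are points $y_k\in U$ such that, for all $q$, $E$ and $R$,
\begin{equation}\label{eq-good}
\limsup_{k\to\infty}\mathsf e_{R_q}(y_k)\leq2^{-q}\;,\qquad\tr\big(E\,\Ga(U(y_k,R\sqrt\hbar))\,E^*\big)\to0\;.
\end{equation}

\medskip\noindent
{\sc Step 6 (Counting states):} Take limits along a free ultrafilter again, and let $y_\infty=\lim y_k$. Subtract the scalar vector $y_k/\sqrt\hbar$ from $Y$. This multiplies $V(\xi)$ by a character of $\R^N$, and affects neither \eqref{eq-weyl} nor \eqref{eq-good}. Now
\begin{equation}\label{eq-mom}
\hbar^{-1}\big\|\,|x-y_k|\,\iota\psi\big\|^2=\sum_j\|Y_j\psi\|^2+\sum_j\|Z_j\psi\|^2\;.
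\end{equation}
Call a bounded sequence $\psi_k\in H_k$ \emph{localized} if this quantity is bounded. Let $\cH$ be the closure of the space of localized sequences in the Hilbert space ultraproduct of the $H_k$.

For localized $\psi$, the part of $\iota\psi$ outside $U(y_k,R\sqrt\hbar)$ has norm $\bigo(1/R)$. So by \eqref{eq-good} every $E$ vanishes on $\cH$. Also, $T(p)$ acts on $\cH$ as $p(y_\infty)$. Since $V(\xi)^*Y_jV(\xi)=Y_j+\bigo(|\xi|)$ in norm, the unitaries $V(\xi)$ preserve localized sequences, and by Duhamel's formula they act on $\cH$ strongly continuously in $\xi$. The last relation in \eqref{eq-weyl} shows that $e^{itB_{jl}}$ preserves $\cH$ for rational $t$, hence so does $B_{jl}$.

Thus on $\cH$ the $B_{jl}$ commute with each other and with the $V(\xi)$, we have $B^2=-p(y_\infty)$, and the Weyl relations hold exactly. Decompose any separable invariant subspace over the joint spectrum of $B$. By the Stone-von Neumann theorem, on each fiber the $V(\xi)$ with $\xi\in T_{y_\infty}M$ form a multiple of the Schr\"odinger representation. Moyal's orthogonality relation \cite[Chapter 1]{Fo} and Minkowski's inequality give
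\begin{equation}\label{eq-bessel}
\int_{T_{y_\infty}M}|\langle V(\xi)\psi,\psi'\rangle|^2\,d\xi\leq(2\pi)^d\|\psi\|^2\|\psi'\|^2\;,\qquad\psi,\psi'\in\cH\;.
\end{equation}

We claim that \emph{the $B_{jl}$ are scalars on $\cH$}. If not, a spectral projector of one of them splits $\cH$ into two non-zero subspaces invariant under the $V(\xi)$. Pick a unit vector in each, and approximate these by localized unit vectors $\psi^1,\psi^2$. If the approximation is good enough, \eqref{eq-bessel} gives
\begin{equation}\label{eq-two}
\sum_{\alpha=1,2}\int_{T_{y_\infty}M}|\langle V(\xi)\psi^\alpha,\psi'\rangle|^2\,d\xi\leq\tfrac32\,(2\pi)^d\|\psi'\|^2\;,\qquad\psi'\in\cH\;.
\end{equation}
Take $R=R_q$ and $\phi=\phi_{y_k}$, and let $\mathsf T\geq0$ be the compression to $\cH$ of the operator defined by the sequence $T(\phi^2)$. Finite orthonormal families in $\cH$ lift to the $H_k$, so by \eqref{eq-good}
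$$(2\pi)^d\tr\mathsf T\leq(2\pi)^d\lim\tr T(\phi^2)\leq(1+2^{-q})\,\mathsf aR^{2d}\;.$$
By the second relation in \eqref{eq-weyl}, for rational $\xi$ the limit of \eqref{eq-mom} on the vector $V(\xi)\psi^\alpha$ is at most $(|\xi|+C)^2$, with $C$ independent of $\xi$ and $q$. The function $(1-t)_+^4$ is convex and decreasing, so Jensen's inequality gives
$$\langle\mathsf TV(\xi)\psi^\alpha,V(\xi)\psi^\alpha\rangle\geq\big(1-(|\xi|+C)^2/R^2\big)_+^4\;.$$
By continuity this holds for all $\xi$. Summing \eqref{eq-two} over the eigenvectors of $\mathsf T$, weighted by the eigenvalues, we arrive at
$$2\int_{\R^{2d}}\big(1-(|\xi|+C)^2/R^2\big)_+^4\,d\xi\leq\tfrac32\,(1+2^{-q})\,\mathsf aR^{2d}\;.$$
Dividing by $\mathsf aR^{2d}$ and letting $q\to\infty$ gives $2\leq3/2$. This contradiction proves the claim.

Hence $B$ acts on $\cH$ as a real matrix $b$ with $b^2=-p(y_\infty)$ (if $\cH=0$, take any such $b$). For every bounded sequence $\psi$, the sequence $T(\phi)\psi$ is localized, because
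$$(x-y_k)\,P\phi\,\iota\psi=P\,(x-y_k)\phi\,\iota\psi+[x,P]\,\phi\,\iota\psi=\bigo(\sqrt\hbar)\;.$$
Therefore $\lim\|(B_{jl}-b_{jl})T(\phi)\|=0$. Moreover, $\tr T(\phi)$ is bounded in $k$, since $\phi$ is dominated by a constant multiple of the function $\phi^2$ associated with $R_{q+1}$. Writing $T(\phi^2)=T(\phi)^2+\Delta(\phi)$ and using \eqref{eq-good}, we get
$$\lim\big|\sigma_r(B_{jl})(y_k)-b_{jl}\,\sigma_r(1)(y_k)\big|\leq C2^{-q}\;.$$
By \eqref{eq-good} again, $|\beta(y_\infty)-b|\leq C2^{-q}$ for all $q$, so $\beta(y_\infty)^2=-p(y_\infty)$. The point $y_\infty$ lies in the closure of the arbitrary open set $U$. By continuity, $\beta^2=-p$ on all of $M$.

\medskip\noindent
{\sc Step 7 (Conclusion):} The form $\om:=-\beta$ is harmonic, hence smooth and closed. The identity $\beta^2=-p$ says that it is non-degenerate and compatible with $g$. Its Poisson bracket is $\{f,h\}=\sum\beta_{jl}f_jh_l$. Since $\sum\beta_{jl}^2=2d$, formulas \eqref{eq-E4}, \eqref{eq-dual} and \eqref{eq-L1} give
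\begin{align*}
\sum_{j,l}\|B_{jl}-T(\beta_{jl})\|_2^2&=\sum_{j,l}\tau\big(B_{jl}^2-2\,T(\beta_{jl})B_{jl}+T(\beta_{jl})^2\big)\\&\longrightarrow2d-4d+2d=0\;.
\end{align*}
By \eqref{eq-E2}, for real $f,h$ we thus have
$$Z(f)^*Z(h)\approx T\Big(\tfrac12\,g(\nabla f,\nabla h)-\tfrac i2\{f,h\}\Big)\;,$$
which by \eqref{eq-ZZ} is \eqref{eq-P3}. The trace formula in \eqref{eq-P1P4} is contained in \eqref{eq-E1}. Finally, for every $m$,
$$\|f\|^{2m}\geq\|T(f)\|^{2m}\geq\tau\big(T(f)^{2m}\big)\to\frac1{\Vol(M,g)}\int f^{2m}\,dv\;,$$
so that $\|T(f)\|\to\|f\|$. This completes the proof of Theorem \ref{thm-main}. \qed

\section{Discussion and questions}

\subsection{Scalar observables do not suffice}\label{subsec-scalar}

In high dimension the lower bound fails if \eqref{eq-U} is required only for scalar functions.

\begin{exam}
By the Minkowski-Hlawka theorem, there is a lattice $\Lambda\subset\R^{2d}$ whose non-zero vectors have length at least $8$, and whose covolume is at most $(64\pi)^d/d!$, the volume of the ball of radius $8$. The torus $\R^{2d}/\Lambda$ contains an open ball of radius $4>\pi$, so it admits a smooth $1$-Lipschitz map $w$ of degree one to $S^{2d}$. Let $M=\R^{2d}/2\pi\Lambda^*$ be the dual flat torus. On $\cK_k=\ell^2(\Lambda/k\Lambda)\otimes\C^{2^d}$, let the character $e^{i\lambda\cdot x}$ act as the shift by $\lambda$, and let $P$ be multiplication by the function $\lambda\mapsto\frac12(1+\gamma\cdot w(\lambda/k))$. Compression to the range of $P$ defines a POVM on $M$.

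Smooth functions of $x$ and of $\lambda/k$ asymptotically commute in norm, and
$$k\,[f,P]=\pm\frac i2\sum_a(\gamma\cdot\partial_aw)\,\partial_af+o(1)\;.$$
So \eqref{eq-U} holds for all complex scalar $f$ with $\hbar_k=1/(2k^2)$. The right hand side of \eqref{eq-deg} tends to a non-zero multiple of $\deg u\cdot\deg w$, so these POVMs are essential. But
$$(2\pi\hbar_k)^d\dim H_k=\tfrac12(2\pi)^d\;,\qquad\Vol(M)\geq(2\pi)^d\,\frac{d!}{32^d}\;,$$
and the second number is the larger one for large $d$.
\end{exam}

\begin{question}
Do scalar observables suffice in dimension four?
\end{question}

\subsection{The least Planck volume of a non-symplectic manifold}

Our proof that $\cV(M,g)>\Vol(M,g)$ for metrics which are not almost-K\"ahler uses compactness, and gives no estimate of the gap. Proposition \ref{prop-constr} bounds $\cV(M,g)$ from above by the volume of any almost-K\"ahler $2d$-manifold with a $1$-Lipschitz map of non-zero degree to $M$.

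\begin{question}
Is $\cV(M,g)$ the infimum of these volumes? What is its value for the round $S^4$?
\end{question}

\subsection{Higher degree}

Theorem \ref{thm-main} describes equality in \eqref{eq-intro} for degree $\pm1$, and Example \ref{exam-twistor} shows that new cases appear for unbounded degree. By Proposition \ref{prop-constr}, equality in a fixed degree $m$ occurs whenever $(M,g)$ has an almost-K\"ahler Riemannian covering with $m$ sheets.

\begin{question}
Suppose that \eqref{eq-intro} is asymptotically an equality along a sequence of bounded non-zero degree. Must $(M,g)$ have a finite almost-K\"ahler covering?
\end{question}

\end{document}
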